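# A many-body fundamental gap theorem and the spectral gap of the Heisenberg antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a gap theorem for discrete Schrödinger operators describing any number of bosons or spins on any graph. Under a local convexity condition, the gap at fixed particle number is at least half the second difference of the ground state energy in the particle number. We deduce that the first excited level of every balanced bipartite Heisenberg antiferromagnet is a single triplet. On the torus $(\mathbb Z/L\mathbb Z)^d$ the gap is at least $2d/L^d$, for every dimension and every spin. This is the order predicted by Anderson in 1952. We also obtain dimension-free gaps on hypercubes and Johnson graphs with no symmetry assumption.

## 1. Introduction

### 1.1 Previous results

Jarret and Jordan [JJ] sought a discrete counterpart of the fundamental gap theorem [AC], as a general tool for bounding gaps of quantum Hamiltonians. They proved sharp bounds for convex potentials on the path, and for convex functions of the Hamming weight in the symmetric subspace of the hypercube. Both problems are tridiagonal, as are the recent extensions in [LT].

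For interacting many-body systems, the closest results are the following.

* **Gaps from a field.** Rayudu and Takahashi [RT] and Bravyi, Gosset, Liu and Wong [BGLW] derived gaps from the Lee–Yang theorem. A Suzuki–Fisher Hamiltonian in a field of strength $\mu$ has gap at least $2\mu$ [BGLW]. This bound vanishes at zero field, and the underlying Lee–Yang property excludes interactions among three or more qubits [W, H].
* **Convexity.** Jiang [J] and Wei [W] proved that the ground state energy of a class of XXZ Hamiltonians is convex in the particle number. This compares only the lowest levels of different sectors.
* **The antiferromagnet.** On a connected balanced bipartite graph the ground state is a unique singlet [LM]. Anderson [A] predicted that, in the ordered phase on $n$ sites, the lowest excitation is a triplet with energy of order $1/n$. Néel order gives the upper bound $O(1/n)$ [HL]. Reflection positivity [DLS, KLS] bounds the energy of *magnetized* states from below, but does not exclude low-lying singlets. I know of no earlier inverse-polynomial lower bound on the full zero-field gap in dimension $d\ge2$.

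### 1.2 Setting

Let $V$ be a finite set of sites with integer capacities $m_x\ge1$, and put $m=\sum_xm_x$. Let $\Omega=\prod_x\{0,\dots,m_x\}$, and let $\Omega_N$ be the set of configurations with $N$ particles. We write $\xi\pm x$ for $\xi$ with one particle added or removed at $x$.

For each site fix a concave function $b_x$ on $\{0,\dots,m_x+1\}$ that is zero at both ends and positive in between. Put $a_x|\xi\rangle=\sqrt{b_x(\xi_x)}\,|\xi-x\rangle$ and
$$H=-\sum_{x\ne y}A_{xy}\,a_x^*a_y+W .$$
The sum is over ordered pairs, $A_{xy}=A_{yx}\ge0$, and $W:\Omega\to\mathbb R$ is a potential. The *hopping graph* consists of the pairs with $A_{xy}>0$. Define
$$\beta_x(\eta)=2b_x(\eta_x+1)-b_x(\eta_x)-b_x(\eta_x+2)\ \ge 0,$$
$$W_{xy}(\eta)=W(\eta+x+y)-W(\eta+x)-W(\eta+y)+W(\eta).$$
We call $H$ **convex** if, wherever these quantities are defined,
$$W_{xx}\ge0,\qquad |W_{xy}|\le A_{xy}\sqrt{\beta_x\beta_y}\quad(x\ne y).\tag{C}$$

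A sum of convex on-site potentials always satisfies (C). There are two main examples of sites.

* **Bosons:** $b_x(k)=k$ for $k\le m_x$. We take $m_x=N+1$, so the cutoff has no effect on sectors with at most $N+1$ particles.
* **Spin $s$:** $m_x=2s$ and $b_x(k)=k(2s+1-k)$. Then $a_x=S_x^-$ and $\beta_x=2$.

Let $H_N$ be the restriction of $H$ to $\Omega_N$, and let $E_N\le E_N'$ be its two lowest eigenvalues. The *gap* of an operator is the difference of its two lowest eigenvalues, counted with multiplicity.

### 1.3 New results

**Theorem 1.** Let $H$ be convex. In (a)–(c) assume $|V|\ge2$ and $1\le N<m$.

**(a)** We have
$$E_N'\ \ge\ \tfrac12\,(E_{N-1}+E_{N+1})\ \ge\ E_N .$$

**(b)** If $W_{xx}\ge\kappa$ and $|W_{xy}|\le A_{xy}\sqrt{\beta_x\beta_y}-\kappa$ for some $\kappa>0$ and all $x\neq y$, then $E_N'-E_N\ge\kappa$.

**(c)** For bosons, suppose that $W_{xx}\ge U>0$ and that the pairs with $A_{xy}\ge t>0$ form a connected graph of diameter $\ell$. Then
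$$E_N'-E_N\ \ge\ \frac U{|V|}\left(\frac{t}{2\|H_{N+1}\|}\right)^{\ell}.$$

**(d)** If all $\beta_x\ge\beta>0$ and $h>0$, then $H-h\sum_x(a_x+a_x^*)$ has gap at least $h\sqrt\beta$.

The first inequality in (a) is the central result: *the neutral gap is at least half the charge gap*. The second extends the convexity theorem of [J, W]. For two qubits, (a) is equivalent to (C).

Part (b) applies to the Johnson graph, whose vertices are the bit strings of a fixed weight. It says that $-\mathrm{Adj}+W$ has gap at least $2-\max|W_{xy}|$. For linear $W$ the constant $2$ is optimal for every length and weight, as one sees by freezing all but two bits with a steep potential.

In (c), exponential dependence on the diameter is unavoidable, already for one particle in a double well. The particle number enters only through $\|H_{N+1}\|$.

With spins $\frac12$, part (d) concerns the full hypercube and allows interactions of every order. With a single large spin it is the hypercube setting of [JJ], where it gives $\sqrt2$ in place of their sharp constant $2$.

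Next consider spins $s_x\ge\frac12$ on at least two sites, with
$$H_\Delta=\sum_{\{x,y\}}J_{xy}\left(S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y\right).\tag{1}$$
We make the assumptions of Lieb and Mattis: the graph of nonzero couplings is connected, and there are signs $\theta_x=\pm1$ with $\theta_x\theta_yJ_{xy}\le0$. Let $E(M)$ be the lowest energy in the sector $\sum_xS^3_x=M$.

**Theorem 2.**

**(a)** If $|\Delta|\le1$ and $\sum_xs_x$ is an integer, the two lowest eigenvalues of $H_\Delta$ are $E(0)$ and $E(1)$.

**(b)** If $\Delta=1$ and $\sum_x\theta_xs_x=0$, the first excited eigenspace is exactly one spin triplet.

**Theorem 3.** Consider (1) on $(\mathbb Z/L\mathbb Z)^d$, with $L\ge4$ even, spin $s$ at every site, and nearest-neighbour couplings equal to $1$. Put $n=L^d$. Then
$$\operatorname{gap}(H_\Delta)\ge\frac{2d\Delta}{n}\quad(0<\Delta\le1),\qquad\quad \operatorname{gap}(H_0)\ge\frac{c(d,s)}{n^4},$$
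where $c(d,s)>0$. The Heisenberg antiferromagnet $H_1$ has gap $\Theta(1/n)$ in each of these cases: $d\ge3$; $d=2$ and $s\ge1$; $d=1$ and $2s$ odd.

The constant $2d$ is within a factor of two of the best possible universal multiple of $d$, since the four-site Heisenberg ring has gap $1=4d/n$. For $s=\frac12$, the model $H_0$ is the hard-core Bose gas at half filling.

**Corollary 4.** In Theorem 3 let $s=\frac12$. For every $h\ge0$, the operator $H_1-h\sum_x\theta_xS_x^1$ has gap at least $2d/(n^2+n)$. Hence adiabatic evolution prepares the zero-field ground state in polynomial time.

The field-induced gaps of [RT, BGLW] give the zero-field ground *energy* in polynomial time. Corollary 4 gives the state itself.

**Method.** We use the $(N+1)$-particle ground state as a metric for measuring gradients of $N$-particle states. Positivity of this metric is a signature condition of the kind that defines Lorentzian polynomials [BH], which Jiang [J] applied to ground states. The overall plan, a continuity argument followed by a gradient estimate, follows the continuum work of Singer, Wong, Yau and Yau [SWYY]. The proof of Theorem 1 uses only linear algebra.

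## 2. A maximum principle

In this section $H$ is convex, its hopping graph is connected, $|V|\ge2$, and $1\le N<m$.

Multiply the coefficient of $|\xi\rangle$ by $\prod_x\prod_{k=1}^{\xi_x}\sqrt{b_x(k)}$, and extend all functions by zero outside $\Omega$. In these coordinates $(a_xf)(\xi)=f(\xi+x)$ and
$$(Hf)(\xi)=W(\xi)f(\xi)-\sum_{i\ne j}A_{ij}\,b_i(\xi_i)\,f(\xi-i+j).\tag{2}$$
Each sector is connected under hopping. By the Perron–Frobenius theorem, its ground state is unique and strictly positive. Let $g,\psi,F$ be the positive ground states on $\Omega_{N-1},\Omega_N,\Omega_{N+1}$ respectively.

For $\eta\in\Omega_{N-1}$, vectors $u,v\in\mathbb R^V$, and a function $\chi$ on $\Omega_N$, put
$$\chi_\eta(v)=\sum_x\chi(\eta+x)v_x,\qquad F_\eta(u,v)=\sum_{x,y}F(\eta+x+y)u_xv_y .$$
These depend only on the coordinates in $V(\eta)=\{x:\eta_x<m_x\}$. Let $X_\eta$ be the space of vectors supported on $V(\eta)$, and let
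$$K_\eta=\{v\in X_\eta:\psi_\eta(v)=0\}.$$
Since $\psi>0$, a nonzero vector in $K_\eta$ has at least two nonzero coordinates.

Define
$$D_\eta(v)=\sum_xF(\eta+2x)\,W_{xx}v_x^2+\sum_{\{x,y\}}F(\eta+x+y)\Big[A_{xy}(\beta_xv_x^2+\beta_yv_y^2)+2W_{xy}v_xv_y\Big].\tag{3}$$
The second sum is over unordered pairs of distinct sites. The coefficients are evaluated at $\eta$, and terms with configurations outside $\Omega$ are omitted. By (C), every term is nonnegative.

Call $\eta'=\eta-i+j\in\Omega_{N-1}$ a *neighbour* of $\eta$ if $A_{ij}>0$, and put $r_{\eta'}=A_{ij}b_i(\eta_i)>0$.

**Lemma 5.** For each $\eta$ there is a linear map $B$ of $X_\eta$ such that, for $v\in X_\eta$ and all functions $\gamma$ on $\Omega_{N-1}$ and $\chi$ on $\Omega_N$,
$$\begin{aligned}
(H\gamma)(\eta)&=W(\eta)\gamma(\eta)-\textstyle\sum_{\eta'}r_{\eta'}\gamma(\eta'),\\
(H\chi)_\eta(v)&=W(\eta)\chi_\eta(v)-\textstyle\sum_{\eta'}r_{\eta'}\chi_{\eta'}(v)+\chi_\eta(Bv),\\
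(HF)_\eta(v,v)&=W(\eta)F_\eta(v,v)-\textstyle\sum_{\eta'}r_{\eta'}F_{\eta'}(v,v)+2F_\eta(v,Bv)+D_\eta(v).
\end{aligned}$$

*Proof.* The first line is (2). For $x\in V(\eta)$ put $w_x=W(\eta+x)-W(\eta)$ and $b_x'=b_x(\eta_x+1)-b_x(\eta_x)$. For $j\in V(\eta)$ set
$$(Bv)_j=w_jv_j-\sum_{i\in V(\eta)\setminus\{j\}}A_{ij}b_i'v_i .$$

For the second line, apply (2) at $\eta+x$, using $b_i(\eta_i+\delta_{ix})=b_i(\eta_i)+\delta_{ix}b'_i$. Multiply by $v_x$ and sum over $x\in V(\eta)$.

For the third line, apply (2) at $\eta+x+y$, using
$$W(\eta+x+y)=W(\eta)+w_x+w_y+W_{xy},$$
$$b_i(\eta_i+\delta_{ix}+\delta_{iy})=b_i(\eta_i)+(\delta_{ix}+\delta_{iy})b_i'-\delta_{ix}\delta_{iy}\beta_i .$$
Multiply by $v_xv_y$ and sum over $x,y\in V(\eta)$. The constant terms give the first two terms of the formula. The first differences give $2F_\eta(v,Bv)$, and the second differences give $D_\eta(v)$.

The only configuration outside $\Omega$ at which we have applied (2) is $\eta+2x$ with $\eta_x=m_x-1$. There both sides of (2) vanish, because $b_x(m_x+1)=0$. ∎

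**Lemma 6 (maximum principle).** Let $\chi$ and $\gamma$ be real, and put
$$P_\zeta(u)=F_\zeta(u,u)+2\chi_\zeta(u)+\gamma(\zeta),\qquad\zeta\in\Omega_{N-1}.$$
Suppose that each $P_\zeta$ is nonpositive on a level set $\Pi_\zeta$ of $\psi_\zeta$. Suppose also that $P_\eta(v)=0$ and $\nabla P_\eta(v)=0$ for some $\eta$ and some $v\in X_\eta$. For each neighbour $\eta'=\eta-i+j$, choose $c_{\eta'}$ so that $v+c_{\eta'}e_i\in\Pi_{\eta'}$. Then
$$E_{N+1}F_\eta(v,v)+2(H\chi)_\eta(v)+(H\gamma)(\eta)=D_\eta(v)+R,\tag{4}$$
where
$$R=\sum_{\eta'}r_{\eta'}\Big[c_{\eta'}^2\,F(\eta'+2i)-P_{\eta'}(v+c_{\eta'}e_i)\Big]\ \ge0 .\tag{5}$$

*Proof.* The key identity is $\eta'+i=\eta+j$. It gives $\psi_{\eta'}(e_i)>0$, so $c_{\eta'}$ exists. It also gives $\partial_iP_{\eta'}(v)=\partial_jP_\eta(v)=0$. Hence
$$P_{\eta'}(v+ce_i)=P_{\eta'}(v)+c^2F(\eta'+2i),$$
and so $R=-\sum_{\eta'} r_{\eta'}P_{\eta'}(v)$.

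By Lemma 5, the left side of (4) equals
$$W(\eta)P_\eta(v)+\nabla P_\eta(v)\cdot Bv-\sum_{\eta'}r_{\eta'}P_{\eta'}(v)+D_\eta(v).$$
The first two terms vanish, which proves (4). Both contributions to each bracket in (5) are nonnegative. ∎

The metric we need is $-F_\eta$ on $K_\eta$. Consider the property
$$F_\eta(v,v)<0\quad\text{for all }\eta\text{ and all nonzero }v\in K_\eta .\tag{L}$$
By *weak* (L) we mean the same statement with $\le$.

**Lemma 7.** Weak (L) always holds. If $D_\eta$ is positive definite on $K_\eta$ for every $\eta$, then (L) holds.

*Proof.* **Step 1: null vectors.** Assume weak (L), and suppose $F_\eta(v,v)=0$ for some $v\in K_\eta$. Then $v$ maximizes the form on $K_\eta$, so $F_\eta(v,\cdot)+\lambda\psi_\eta=0$ for some $\lambda$. Apply Lemma 6 with $\chi=\lambda\psi$, $\gamma=0$ and $\Pi_\zeta=\{\psi_\zeta=0\}$. The left side of (4) is zero, so
$$D_\eta(v)=0\quad\text{and}\quad R=0.\tag{6}$$
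Thus the second assertion follows from the first.

**Step 2: strict data.** Call $(A,b,W)$ *strict* if all inequalities in (C) are strict. Then all $A_{xy}$ and $\beta_x$ are positive, and $D_\eta$ is positive definite on $K_\eta$.

Along a path of strict data, the normalized ground states vary continuously. Property (L) is open and weak (L) is closed. By Step 1 they are equivalent. So (L) holds along the whole path if it holds at one point.

Given strict data, first deform $W$ linearly to $W^0(\xi)=-\sum_xb_x(\xi_x)$. This preserves strictness, since $W^0_{xx}=\beta_x>0$ and $W^0_{xy}=0$ for $x\ne y$. Then deform $A_{xy}$ linearly to $1$ and $b_x(k)$ linearly to $k(m_x+1-k)$, keeping $W=-\sum_xb_x(\xi_x)$.

At the endpoint, let $f(\xi)=\prod_xm_x!/(m_x-\xi_x)!$. It satisfies $f(\xi+y)=(m_y-\xi_y)f(\xi)$ and $b_x(\xi_x)f(\xi-x)=\xi_xf(\xi)$. By (2), $Hf=-k(m-k+1)f$ on $\Omega_k$. Being positive, $f$ is the ground state in every sector. With $\rho_x=m_x-\eta_x$,
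$$\psi_\eta(v)=f(\eta)\sum_x\rho_xv_x,\qquad F_\eta(v,v)=f(\eta)\Big[\Big(\sum_x\rho_xv_x\Big)^2-\sum_x\rho_xv_x^2\Big].$$
So (L) holds at the endpoint, and hence for all strict data.

**Step 3: limits.** Any convex data are the limit, as $\varepsilon\downarrow0$, of the strict data
$$A_{xy}+\varepsilon,\qquad b_x(k)+\varepsilon k(m_x+1-k),\qquad W+\varepsilon\textstyle\sum_x\xi_x^2 .\tag{7}$$
Weak (L) passes to the limit. ∎

**Proposition 8.** Assume (L).

**(i)** Let $\phi$ be a real eigenvector of $H_N$ with eigenvalue $E$, not proportional to $\psi$. There are $\eta$ and a nonzero $v\in K_\eta$ such that
$$(2E-E_{N-1}-E_{N+1})\,|F_\eta(v,v)|=D_\eta(v)+R .\tag{8}$$
Here $R$ is given by (5) with $\Pi_\zeta=\{\psi_\zeta=0\}$.

**(ii)** There are $\eta$ and $v\in X_\eta$ with $F_\eta(v,v)>0$ such that
$$(E_{N-1}+E_{N+1}-2E_N)\,F_\eta(v,v)\ge D_\eta(v).\tag{9}$$

*Proof.* (i) Since $\phi/\psi$ is not constant, it takes different values at some pair $\zeta+x$, $\zeta+y$. So $\phi_\zeta$ does not vanish on $K_\zeta$. By (L), we can rescale $\phi$ so that
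$$\max_\zeta\ \max_{0\ne u\in K_\zeta}\ \frac{\phi_\zeta(u)^2}{g(\zeta)\,|F_\zeta(u,u)|}=1 .$$
The arithmetic–geometric mean inequality gives
$$F_\zeta(u,u)+2\phi_\zeta(u)-g(\zeta)\le0\qquad(u\in K_\zeta).$$
Equality holds exactly when $\phi_\zeta(u)=-F_\zeta(u,u)=g(\zeta)$. Call such a pair $(\zeta,u)$ a *contact pair*. Rescaling a maximizing vector produces one.

Let $(\eta,v)$ be any contact pair. By Lagrange multipliers, $F_\eta(v,\cdot)+\phi_\eta+\lambda\psi_\eta=0$ for some $\lambda$. Apply Lemma 6 with $\chi=\phi+\lambda\psi$ and $\gamma=-g$. The left side of (4) is $(2E-E_{N+1}-E_{N-1})g(\eta)$. This proves (8), at every contact pair.

(ii) Let $\Pi_\zeta=\{u:\psi_\zeta(u)=g(\zeta)\}$. By (L), $F_\zeta(u,u)$ attains a maximum on $\Pi_\zeta\cap X_\zeta$. Testing a vector that is positive on $V(\zeta)$ shows that this maximum is positive. Rescale $F$ so that the largest value of $F_\zeta(u,u)/g(\zeta)$, over all $\zeta$ and $u\in\Pi_\zeta$, equals $1$.

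At a maximizer $(\eta,v)$ with $v\in X_\eta$, we have $F_\eta(v,\cdot)=\lambda\psi_\eta$. Evaluating at $v$ gives $\lambda=1$. Lemma 6 with $\chi=-\psi$ and $\gamma=g$ now gives (9). ∎

## 3. Proof of Theorem 1

**(a)** For strict data, (L) holds, and (8) and (9) give the two inequalities. The general case follows from (7) and continuity of eigenvalues.

For (b) and (c) we use the following consequence of (8) and (9). If (L) holds and $D_\eta(v)\ge\kappa|F_\eta(v,v)|$ for all $\eta$ and $v$, then
$$2(E_N'-E_N)=(2E'_N-E_{N-1}-E_{N+1})+(E_{N-1}+E_{N+1}-2E_N)\ge2\kappa .\tag{10}$$

**(b)** The data are strict, so (L) holds. By (3),
$$D_\eta(v)\ge\kappa\sum_{x,y}F(\eta+x+y)|v_xv_y|\ge\kappa|F_\eta(v,v)|.$$
Now apply (10).

**(c)** Here $D_\eta(v)\ge U\sum_xF(\eta+2x)v_x^2$. This is positive definite, so (L) holds.

Put $Z=2\|H_{N+1}\|/t\ge1$. The eigenvalue equation at $\eta+x+y$ gives $F(\eta+x+y')\le Z\,F(\eta+x+y)$ whenever $A_{yy'}\ge t$. Iterating along a path from $x$ to $y$ gives $F(\eta+x+y)\le Z^\ell F(\eta+2x)$. Therefore
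$$|F_\eta(v,v)|\le\sum_{x,y}F(\eta+x+y)v_x^2\le\frac{|V|Z^\ell}U\,D_\eta(v).$$
Now apply (10).

**(d)** Add a reservoir site $o$ of capacity $m+4$, with $b_o(k)=1$ for $1\le k\le m+4$. Put $A_{ox}=h$, and let $W$ be independent of $\xi_o$. The enlarged system is convex and connected.

Take $N=m+2$. In each of the sectors $N-1,N,N+1$, forgetting $\xi_o$ identifies the Hamiltonian with $H-h\sum_x(a_x+a_x^*)$. So the three ground energies agree, and we may normalize $F(\xi+o)=\psi(\xi)$.

Below, $j$ runs over $V(\eta)\setminus\{o\}$. The pairs $\{o,j\}$ in (3) give
$$D_\eta(v)\ge h\beta\sum_j\psi(\eta+j)v_j^2 .$$
This is positive definite on $K_\eta$, so (L) holds.

Apply (8) to a first excited state. In $R$, keep only the terms containing $c_{\eta'}^2$ for the neighbours $\eta'=\eta-o+j$. For these,
$$r_{\eta'}=h,\qquad F(\eta'+2o)=\psi(\eta+j),\qquad c_{\eta'}=-\frac{F_\eta(v,e_j)}{\psi(\eta+j)} .$$
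If $\Gamma$ denotes the gap, then
$$2\Gamma\,|F_\eta(v,v)|\ \ge\ h\sum_j\left[\beta\,\psi(\eta+j)v_j^2+\frac{F_\eta(v,e_j)^2}{\psi(\eta+j)}\right]\ \ge\ 2h\sqrt\beta\,\sum_j|v_jF_\eta(v,e_j)| .$$
Since $F_\eta(v,e_o)=\psi_\eta(v)=0$, the last sum is at least $|F_\eta(v,v)|$. Hence $\Gamma\ge h\sqrt\beta$. ∎

## 4. Proof of Theorem 2

Rotate the spins with $\theta_x=-1$ by $\pi$ about the third axis, and put $\xi_x=s_x+S_x^3$. Then (1) has the form of §1.2, with
$$A_{xy}=|J_{xy}|/2,\qquad\beta_x=2,\qquad W_{xx}=0,\qquad W_{xy}=\Delta J_{xy}.$$
So it is convex for $|\Delta|\le1$. Put $N=\sum_xs_x$, so that $E(M)=E_{N+M}$.

**(a)** By spin-flip symmetry, $E(M)$ is even in $M$. By Theorem 1(a) it is convex, and hence nondecreasing in $|M|$. Theorem 1(a) also gives $E_N'\ge E(1)$. So, apart from the ground state of the sector $M=0$, every level has energy at least $E(1)$.

**(b)** By the Lieb–Mattis theorem the ground state is a unique singlet, so $E(1)>E(0)$. Convexity gives $E(2)>E(1)$, if that sector exists. Thus the first excited eigenspace contains a triplet and no higher spin. Every multiplet contributes one dimension to the sector $M=0$. It therefore suffices to show that $E(1)$ is a simple eigenvalue of $H_N$.

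*Reduction to spin $\frac12$.* Replace each spin $s_x$ by a sum of $2s_x$ spins $\frac12$. The new system satisfies the same hypotheses. The original system is its restriction to the vectors that are symmetric within each group. This subspace contains the unique positive ground state of every sector. So $E(1)$ is unchanged, and its multiplicity cannot decrease. We may therefore assume that all spins are $\frac12$.

Now (3) becomes
$$D_\eta(v)=\sum_{\{x,y\}\subset V(\eta)}|J_{xy}|\,F(\eta+x+y)\,(\theta_xv_x-\theta_yv_y)^2 .$$
Choose $\eta^*\in\Omega_{N-1}$ whose empty sites induce a connected subgraph. Then
$$D_{\eta^*}(v)=0\quad\Longrightarrow\quad v\text{ is a multiple of }\theta\text{ on }V(\eta^*).\tag{11}$$
The total lowering operator is $Q=\sum_x\theta_xa_x$, and it commutes with $H$.

*Property (L) holds.* Weak (L) holds by Lemma 7. Suppose $F_\eta(v,v)=0$ for some nonzero $v\in K_\eta$. By (6), $R=0$. So for each neighbour $\eta'=\eta-i+j$, the restriction of $v+c_{\eta'}e_i$ to $V(\eta')$ is a null vector in $K_{\eta'}$. It is nonzero, because $v_i=0$, $v$ has at least two nonzero coordinates, and only coordinate $j$ is dropped.

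Since $\Omega_{N-1}$ is connected, there is a nonzero null vector at $\eta^*$. By (6) and (11) it is a multiple of $\theta$. Hence
$$(Q^2F)(\eta^*)=F_{\eta^*}(\theta,\theta)=0.$$
But $Q^2$ is injective on the sector $M=1$, by the representation theory of $SU(2)$. So $Q^2F$ is a nonzero eigenvector on $\Omega_{N-1}$ with eigenvalue $E(1)=E(-1)$. It is therefore a nonzero multiple of $g>0$, a contradiction.

*Simplicity.* Let $\phi\neq0$ be a real eigenvector of $H_N$ with eigenvalue $E(1)$, scaled as in Proposition 8(i). The left side of (8) vanishes. So $D_\eta(v)=R=0$ at every contact pair.

By (5), $R=0$ means that every neighbour of $\eta$ also carries a contact pair. Hence there is a contact pair $(\eta^*,v)$. By (11), $v=\lambda\theta$ on $V(\eta^*)$ for some $\lambda$, and so
$$\lambda\,(Q\phi)(\eta^*)=\phi_{\eta^*}(v)=g(\eta^*)\ne0 .$$
Thus the linear functional $\phi\mapsto(Q\phi)(\eta^*)$ is injective on the real eigenspace, which must be one-dimensional. ∎

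## 5. Proof of Theorem 3 and Corollary 4

By Theorem 2(a), the gap equals $E(1)-E(0)$. We bound this difference by reflection positivity. Section 5.1 is the Gaussian domination argument of [DLS, KLS], included for completeness. Section 5.2 uses a remainder term in that argument.

Let $\theta_x$ be the parity of $x$. Starting again from (1), rotate the odd spins by $\pi$ about the second axis. The magnetization becomes $\hat M=\sum_x\theta_xS_x^3$, and the Hamiltonian becomes the real matrix
$$\tilde H=-\sum_{\langle xy\rangle}\Big[\tfrac12S_x^+S_y^++\tfrac12S_x^-S_y^-+\Delta S^3_xS_y^3\Big].$$

Cut the torus into two halves by a pair of planes that bisect bonds, and identify the halves by reflection. A real unit vector has a Schmidt decomposition $\Psi=\sum_k\sigma_k\,p_k\otimes q_k$ with $\sigma_k\ge0$. Put
$$\Psi_-=\sum_k\sigma_k\,p_k\otimes p_k,\qquad\Psi_+=\sum_k\sigma_k\,q_k\otimes q_k .$$
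For real matrices $X,Y$, write $X_{kl}=\langle p_k,Xp_l\rangle$ and $Y_{kl}=\langle q_k,Yq_l\rangle$. Then
$$\begin{aligned}
\tfrac12\langle X\otimes X\rangle_{\Psi_-}+\tfrac12\langle Y\otimes Y\rangle_{\Psi_+}-\langle X\otimes Y\rangle_\Psi
&=\tfrac12\sum_{k,l}\sigma_k\sigma_l(X_{kl}-Y_{kl})^2\\
&\ge\tfrac12\,\langle X\otimes1-1\otimes Y\rangle_\Psi^2 .
\end{aligned}\tag{12}$$
For the inequality, keep the terms $k=l$ and apply Cauchy–Schwarz, using $\sum_k\sigma_k^2=1$.

### 5.1 The case $\Delta>0$

For $h\in\mathbb R^V$ put $Z_x=S_x^3-h_x$. Let $e(h)$ be the lowest eigenvalue of
$$\tilde H(h)=\sum_{\langle xy\rangle}\Big[-\tfrac12S_x^+S_y^+-\tfrac12S_x^-S_y^-+\tfrac\Delta2(Z_x-Z_y)^2\Big]-d\Delta\sum_x(S_x^3)^2 .$$
For constant $h$ this operator equals $\tilde H$.

Every term coupling the two halves has the form $-X\otimes Y$, where $X$ and $Y$ are given by the same formula on their respective halves. Let $h^\pm$ be the reflection-symmetric extensions of the two halves of $h$. Take $\Psi$ to be a real ground state of $\tilde H(h)$, and use $\Psi_\pm$ as trial states for $\tilde H(h^\pm)$. The terms within one half keep their expectations, so (12) gives
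$$e(h)\ge\tfrac12e(h^-)+\tfrac12e(h^+).$$

Among the minimizers of $e$ on $\{\pm1/n\}^V$, choose one with the fewest bonds on which $h_x\ne h_y$. If there is such a bond, cut through it. Then $h^-$ and $h^+$ are both minimizers, and one of them has fewer such bonds. So the chosen minimizer is constant, and $e(\theta/n)\ge E(0)$.

Expanding the squares gives
$$\tilde H(\theta/n)=\tilde H-\frac{4d\Delta}n\hat M+\frac{2d\Delta}n .$$
Restricting to $\hat M=1$ yields $E(1)-E(0)\ge2d\Delta/n$.

### 5.2 The case $\Delta=0$

Fix a cut and write
$$\tilde H=G\otimes1+1\otimes G-\sum_\alpha C_\alpha\otimes C_\alpha .$$
Here $\|G\|=O(n)$, and the $C_\alpha$ are the matrices $S_x^\pm/\sqrt2$ for sites $x$ next to the cut. All constants depend only on $d$ and $s$. The Dyson expansion reads
$$e^{-\tau\tilde H}=\int X_\omega\otimes X_\omega\,d\omega,\qquad X_\omega=e^{-t_0G}C_{\alpha_1}e^{-t_1G}\cdots C_{\alpha_k}e^{-t_kG}.$$
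The positive measure $d\omega$ sums over $k$ and the labels $\alpha_1,\dots,\alpha_k$. It integrates over the simplex $t_0+\dots+t_k=\tau$, $t_i\ge0$, which has mass $\tau^k/k!$.

Let $\Psi$ be the real unit ground state of the sector $\hat M=1$, and put $\delta(X)=\langle X\otimes1-1\otimes X\rangle_\Psi$. By uniqueness of $\Psi$ and translation invariance of (1), $\langle S_x^3\rangle_\Psi=\theta_x/n$. Hence $|\delta(S^3_x)|=2/n$ for $x$ next to the cut. Since $S^3_x=\frac12S_x^+S_x^--\frac12S_x^-S_x^+$, there are labels $\alpha,\alpha'$ with $|\delta(C_\alpha C_{\alpha'})|\ge1/n$.

Take $\tau=c_1/n^2$ with $c_1>0$ small. Every word with $k=2$ and these labels satisfies
$$\|X_\omega-C_\alpha C_{\alpha'}\|\le\|C_\alpha\|\,\|C_{\alpha'}\|\,(e^{\tau\|G\|}-1)\le\frac1{4n}.$$
So $|\delta(X_\omega)|\ge1/(2n)$ on a set of mass $\tau^2/2$. Integrating (12) with $X=Y=X_\omega$ gives
$$e^{-\tau E(0)}-e^{-\tau E(1)}\ \ge\ \frac12\int\delta(X_\omega)^2\,d\omega\ \ge\ \frac{\tau^2}{16n^2}.$$
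The left side is at most $\tau\,(E(1)-E(0))\,e^{-\tau E(0)}$, and $\tau|E(0)|=O(1)$. Hence $E(1)-E(0)\ge c/n^4$.

### 5.3 The matching upper bounds

These are known. Return to (1) with $\Delta=1$, and put $\mathcal O=\sum_x\theta_xS_x^3$.

If $d\ge3$, or if $d=2$ and $s\ge1$, the ground state has Néel order: $\langle \mathcal O^2\rangle\ge qn^2$ for some $q>0$ and all large $L$ ([DLS, NP, KLS]; see [T, Chapter 4]). Also $\langle \mathcal O\rangle=0$, since the ground state is a singlet. As in [HL], the variational principle gives
$$\operatorname{gap}(H_1)\le\frac{\langle[\mathcal O,[H_1,\mathcal O]]\rangle}{2\langle \mathcal O^2\rangle}=O(1/n).$$

If $d=1$ and $2s$ is odd, the bound $O(1/L)$ is the Lieb–Schultz–Mattis theorem [LSM, AL]. This completes the proof of Theorem 3. ∎

### 5.4 Proof of Corollary 4

We use the following case of [BGLW, Theorem 1]. Let $\sigma^a=2S^a$, and suppose $J^1_{xy}\ge\max(|J^2_{xy}|,|J^3_{xy}|)$ and $\mu\ge0$. Then
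$$-\sum_{\{x,y\}}\sum_{a=1}^3J_{xy}^a\sigma_x^a\sigma_y^a-\mu\sum_x\sigma_x^1$$
has gap at least $2\mu$.

After the rotation of §4, our operator has this form with $\mu=h/2$. So its gap is at least $h$. By Theorem 3 and Weyl's inequality, its gap is also at least $2d/n-hn$. The larger of these two numbers is at least $2d/(n^2+n)$.

For polynomially large $h$, the ground state is inverse-polynomially close to a product state. Lowering $h$ to zero then prepares the ground state of $H_1$ in polynomial time, by the adiabatic theorem. ∎

## 6. What remains open

The exponent $4$ for the XY model is presumably not optimal; one expects a gap of order $1/n$. I have also not proved an inverse-polynomial gap at arbitrary filling on the torus. Theorem 1(a) shows that it would follow from an inverse-polynomial lower bound on $E_{N-1}+E_{N+1}-2E_N$.
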